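# The sharp regularity of the response for intermittent maps: quasianalytic, but not analytic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The invariant density of the Liverani–Saussol–Vaienti map $T_\alpha$ is known to be once differentiable in $\alpha$. We prove that it is infinitely differentiable, and that at every $\alpha>0$ its Taylor coefficients $a_k$ satisfy $\limsup \|a_k\|^{1/k}/\log k=1/(\pi\alpha)$. Consequently, the response of every bounded observable is quasianalytic on $(0,1)$. It is nowhere analytic for a generic $C^\infty$ observable. If the observable is analytic at the neutral fixed point, the response is analytic and continues analytically through $\alpha=1$.

## 1. Introduction

For $\alpha\ge0$ let
$$
T_\alpha(x)=\begin{cases}E_\alpha(x):=x\bigl(1+(2x)^\alpha\bigr),&0\le x\le 1/2,\\ 2x-1,&1/2<x\le1.\end{cases}
$$
Up to scaling, $T_\alpha$ has a unique absolutely continuous $\sigma$-finite invariant measure [LSV, T]. Let $h_\alpha$ be its density, normalised by $\int_{1/2}^1h_\alpha=1$. The mass $Z(\alpha)=\int_0^1h_\alpha$ is finite exactly when $\alpha<1$. In that case put
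$$
\rho_\alpha=h_\alpha/Z(\alpha),\qquad R_\varphi(\alpha)=\int_0^1\varphi\,\rho_\alpha\,dx .
$$
Let $\mathcal B_\beta$ be the space of continuous functions on $(0,1]$ with finite norm $\|F\|_\beta=\sup x^\beta|F(x)|$.

### Previous results

- Korepanov [K] proved that $R_\varphi$ is $C^1$ on $(0,1-1/q)$ for $\varphi\in L^q$, and that $|\partial_\alpha\rho_\alpha(x)|\le Cx^{-\alpha}(1-\log x)$.
- Baladi and Todd [BT] independently proved differentiability on $[0,1-1/q)$, with a formula for the derivative.
- Bahsoun and Saussol [BS] proved that $\alpha\mapsto h_\alpha\in\mathcal B_\beta$ is differentiable on $(0,\beta)$, including the infinite measure case.
- Arima [A] proved that for Hölder $\varphi$, the response has a one-sided derivative at $\alpha=1$.
- Korepanov, Wei and Wormell [KWW] proved that $h_\alpha(x)$ is analytic in $x$ for fixed $\alpha$.

Linear response has also been extended to other intermittent families [L, E, AB]. To my knowledge, the known results on the dependence of $h_\alpha$ and $R_\varphi$ on $\alpha$ are all of first order.

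### New results

Write $\ell_k=\log(k+2)$.

**Theorem A.**

**(a)** The function $h_\alpha(x)$ is jointly real analytic on $(0,\infty)\times(0,1]$. For each compact $I\subset(0,\infty)$ there is $C$ such that
$$|\partial_\alpha^kh_\alpha(x)|\le C^{k+1}k!\,x^{-\alpha}(1-\log x)^k\qquad(k\ge0,\ \alpha\in I,\ 0<x\le1).$$

**(b)** For every $\beta>0$, the map $\alpha\mapsto h_\alpha$ is $C^\infty$ from $[0,\beta)$ to $\mathcal B_\beta$. For each compact $I\subset(0,\beta)$ and $\varepsilon>0$ there is $C$ such that
$$
\|\partial_\alpha^kh_\alpha\|_\beta\le C\,k!\Bigl(\frac{(1+\varepsilon)\ell_k}{\pi\alpha}\Bigr)^k\qquad(k\ge0,\ \alpha\in I).\tag{1}
$$

**(c)** This is sharp at every $\alpha\in(0,\beta)$:
$$
\limsup_{k\to\infty}\frac1{\log k}\Bigl(\frac{\|\partial_\alpha^kh_\alpha\|_\beta}{k!}\Bigr)^{1/k}=\frac1{\pi\alpha}.
$$
In particular, $\alpha\mapsto h_\alpha\in\mathcal B_\beta$ is nowhere analytic.

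The same statements hold for $\rho_\alpha$, with $\alpha<1$ and $\beta\le1$.

**Theorem B.**

**(a)** If $\varphi\in L^q$ with $1<q\le\infty$, then $R_\varphi$ is $C^\infty$ on $[0,1-1/q)$. On compact subsets of $(0,1-1/q)$, its derivatives obey the bound in (1).

**(b)** For $\varphi$ in a residual subset of $C^\infty[0,1]$,
$$\limsup_{k\to\infty}\frac1{\log k}\Bigl(\frac{|R^{(k)}_\varphi(\alpha)|}{k!}\Bigr)^{1/k}=\frac1{\pi\alpha}\qquad\text{for all rational }\alpha\in(0,1).$$
For these $\varphi$, the response is nowhere analytic.

**(c)** Suppose $\varphi\in L^1$ and $|\varphi(x)-\varphi(0)|\le Cx^\eta$ near $0$, for some $\eta>0$. Set $R_\varphi(1)=\varphi(0)$. Then $R_\varphi$ is $C^\infty$ on the closed interval $[0,1]$, and its derivatives obey the bound in (1) on compact subsets of $(0,1]$.

**(d)** If $\varphi\in L^1$ agrees near $0$ with a convergent power series, then $R_\varphi$ extends holomorphically to a complex neighbourhood of $(0,1]$.

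Denjoy's theorem (see [H, Theorem 1.3.8]) says that a smooth function on an interval with $|F^{(k)}|\le C^{k+1}k!\,\ell_k^k$ for all $k$ is determined by its Taylor series at any one point. At an accumulation point of critical points, all derivatives of positive order vanish. Hence Theorem B(a) gives the following.

**Corollary.** For $\varphi\in L^q$, the Taylor series of $R_\varphi$ at a single point of $(0,1-1/q)$ determines $R_\varphi$ on that whole interval. Either $R_\varphi$ is constant there, or its critical points there are isolated.

Quasianalyticity at $\alpha=0$ is not claimed.

### Method

Near $x=0$ we write the density as a holomorphic function of three independent variables: $\alpha$, $x$ and $u=(2x)^{-\alpha}$. This function has a Gevrey expansion in $1/u$ for $|\arg u|<\pi$, which gives the upper bound. A nontrivial Stokes phenomenon gives the matching lower bound.

Inducing is used as in [K, BS]. Transfer operators on spaces of holomorphic functions go back to Ruelle [R]. Sectorial sums, Gevrey expansions and Fourier expansions in a Fatou coordinate are classical tools of the Écalle–Voronin theory of parabolic germs; see [DS]. The Fatou coordinate (Abel function) of $T_\alpha$ is used for fixed $\alpha$ in [KWW].

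Throughout, $c,C>0$ are constants that may change from line to line, and $\operatorname{Log}$ is the principal logarithm.

## 2. Complex extension of the density

Let $b=b_\alpha=E_\alpha^{-1}$ and $\psi_\alpha(y)=\frac12h_\alpha(\frac{1+y}2)$. Invariance of $h_\alpha$ reads
$$
h_\alpha(x)=b'(x)\,h_\alpha(b(x))+\psi_\alpha(x).\tag{2}
$$
We use the following standard facts about inducing [T, K, BS]. In the coordinate $y=2x-1$, the first return map to $[1/2,1]$ has inverse branches $\chi_n(y)=b^n(\frac{1+y}2)$, $n\ge0$, with $0<\chi_n'\le\frac12$. Its transfer operator
$$\mathcal L_\alpha F=\sum_{n\ge0}(F\circ\chi_n)\,\chi_n'$$
preserves $\int_0^1F$. Its fixed space in $C[0,1]$ is spanned by $\psi_\alpha$, which is strictly positive and has integral $1$. Finally,
$$
h_\alpha(x)=\sum_{n\ge0}\psi_\alpha(b^nx)\,(b^n)'(x).\tag{3}
$$

### Orbits near the neutral point

In the coordinate $u=(2x)^{-\alpha}$, the map $E_\alpha$ becomes $f(u)=u(1+1/u)^{-\alpha}$. For bounded complex $\alpha$ and large $|u|$, it has a jointly holomorphic inverse $g(u)=u+\alpha+O(1/u)$. For $n\in\mathbb Z$ put $u_n=g^n(u)$, and define $w_n,d_n$ by
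$$
w_0=d_0=1,\qquad w_n=\frac{w_{n-1}}{1+1/u_n},\qquad d_n=\frac{d_{n-1}}{1+(1+\alpha)/u_n}.
$$
For real $\alpha>0$, small $x>0$, $u=(2x)^{-\alpha}$ and $n\ge0$, we have $b^n(x)=xw_n$ and $(b^n)'(x)=d_n$.

Fix $\alpha_0>0$ and $\theta\in(\pi/2,\pi)$. Put $\kappa=1/(2\alpha_0)$ and
$$\Sigma^+=\{|u|>R_0,\ |\arg u|<\theta\},\qquad \Sigma^-=-\Sigma^+ .$$
Let $D$ be a disc centred at $\alpha_0$ on which $\operatorname{Re}(1/\alpha)\ge\kappa$. We shrink $D$ and increase $R_0$ when necessary. Constants may depend on $\alpha_0$ and $\theta$.

**Lemma 1.** For $\alpha\in D$, $u\in\Sigma^\pm$ and $\pm n\ge0$, the point $u_n$ is defined, and
$$
|u_n|\asymp|u|+|n|,\qquad |w_n|\le C\Bigl(1+\frac{|n|}{|u|}\Bigr)^{-\kappa},\qquad |d_n|\le C\Bigl(1+\frac{|n|}{|u|}\Bigr)^{-1-\kappa}.
$$
In particular, $\sum_{\pm n\ge0}|d_n|\le C|u|$.

*Proof.* Take the sign $+$. There is $c_1>0$, depending only on $\theta$, with $\operatorname{dist}(u+s,(-\infty,0])\ge c_1(|u|+s)$ for all $s\ge0$. If $D$ is small and $R_0$ is large, induction gives
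$$|u_n-u-n\alpha_0|\le \tfrac12c_1n\alpha_0,\qquad \operatorname{dist}(u_n,(-\infty,0])\ge\tfrac12c_1(|u|+n\alpha_0).$$
This proves the first estimate.

Next, $\operatorname{Log}u_n-\operatorname{Log}u_{n-1}=\alpha\operatorname{Log}(1+1/u_n)$, since both sides are small and have the same exponential. Hence
$$w_n=\exp\bigl(-(\operatorname{Log}u_n-\operatorname{Log}u)/\alpha\bigr),$$
which gives the second estimate.

Finally, $1+(1+\alpha)v=(1+v)^{1+\alpha}e^{O(v^2)}$ and $\sum|u_n|^{-2}\le C$. Thus $d_n=w_n\,(u/u_n)\,e^{O(1)}$.

For the sign $-$, use $f(u)=u-\alpha+O(1/u)$ and $\operatorname{Log}(-u)$ in the same way. ∎

Any $x_0\in(0,1]$ is brought close to $0$ by finitely many iterates of $b$. So Lemma 1 shows that $(\alpha_0,x_0)$ has a complex neighbourhood on which all the $b_\alpha^n(x)$ are jointly holomorphic, with
$$
|b^n|\le C(n+1)^{-\kappa},\qquad|(b^n)'|\le C(n+1)^{-1-\kappa}.\tag{4}
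$$

### The induced density

Let $W_\delta$ be the open complex $\delta$-neighbourhood of $[0,1]$.

**Lemma 2.** For some $\delta>0$, the map $\alpha\mapsto\psi_\alpha$ extends to a holomorphic map from a neighbourhood of $\alpha_0$ to $H^\infty(W_\delta)$. Moreover, $h_\alpha(x)$ is jointly analytic on $(0,\infty)\times(0,1]$.

*Proof.* By (4) and Cauchy's estimates, the $\chi_n$ and $\chi_n'$ are equicontinuous on a complex neighbourhood of $\{\alpha_0\}\times[0,1]$. So for small $\delta$ we have $|\chi_n'|\le0.6$ on $W_\delta$ at $\alpha=\alpha_0$. It follows that $\chi_n(W_\delta)\subset W_{3\delta/4}$ for all $n$ and all complex $\alpha$ near $\alpha_0$. By (4) and Montel's theorem, $\mathcal L_\alpha$ is a holomorphic family of compact operators on $H^\infty(W_\delta)$.

Let $\alpha$ be real. The functional $\int_0^1$ is fixed by the adjoint, so $1$ is an eigenvalue of $\mathcal L_\alpha$. By the identity theorem, the eigenspace is spanned by an extension of $\psi_\alpha$. The equation $(\mathcal L_\alpha-1)F=\psi_\alpha$ has no solution, as integration shows. Thus the eigenvalue is algebraically simple.

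The Riesz projection $\mathcal P_\alpha$ for a small circle about $1$ therefore has rank one and is holomorphic near $\alpha_0$. For real $\alpha$ we have $\psi_\alpha=\mathcal P_\alpha1$. This proves the first claim. The second follows from (3) and (4). ∎

For $\alpha\in D$, $|x|<\delta_1$ with $\delta_1$ small, and $u\in\Sigma^\pm$, define
$$
\Phi^+(\alpha,x,u)=\sum_{n\ge0}\psi_\alpha(xw_n)\,d_n,\qquad \Phi^-(\alpha,x,u)=-\sum_{n<0}\psi_\alpha(xw_n)\,d_n .
$$
These functions are holomorphic in three independent variables, and their defining series do not depend on $\theta$. By Lemma 1 and (3),
$$
|\Phi^\pm|\le C|u|,\qquad h_\alpha(x)=\Phi^+\bigl(\alpha,x,(2x)^{-\alpha}\bigr)\quad\text{for real }\alpha\in D\text{ and small }x>0.\tag{5}
$$

## 3. A Gevrey expansion

**Lemma 3.** After decreasing $\delta_1$, there are holomorphic functions $c_j(\alpha,x)$ on $D\times\{|x|<\delta_1\}$ such that, for all $j\ge0$, $N\ge1$ and $u\in\Sigma^+$,
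$$
|c_j|\le C^{j+1}j!,\qquad\Bigl|\Phi^+(\alpha,x,u)-\sum_{j<N}c_j(\alpha,x)u^{1-j}\Bigr|\le C^{N+1}N!\,|u|^{1-N}.
$$
Moreover, $c_0(\alpha,0)=\psi_\alpha(0)$.

*Proof.* Write $\psi_\alpha(x)=\sum_m\psi_{\alpha,m}x^m$, where $|\psi_{\alpha,m}|\le C^{m+1}$. Then
$$\Phi^+=\sum_m\psi_{\alpha,m}x^m\sum_{n\ge0}w_n^md_n.$$
Fix $m$ and put $V_n=w_n^md_n$. All constants below are independent of $m$. Define
$$
J(v)=(1+v)^m\bigl(1+(1+\alpha)v\bigr),\qquad B_j(v)=\frac{J(v)(1+v)^{(j-1)\alpha}-1}{v},\qquad M_j=m+1+j .
$$

*The formal solution.* We have $|B_j(0)|=|m+1+j\alpha|\ge cM_j$. So the formal identity
$$\sum_{j\ge0}a_jv^jB_j(v)=J(v)$$
determines coefficients $a_j=a_{m,j}(\alpha)$, holomorphic in $\alpha$, with $a_0=1/(m+1)$.

On $|v|=1/(2M_j)$ we have $|B_j|\le CM_j$. Hence the $l$-th Taylor coefficient of $B_j$ has modulus at most $CM_j(2M_j)^l$. Likewise, that of $J$ has modulus at most $C(2M_0)^l$. Comparing coefficients of $v^n$ gives
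$$
|a_n|\le C(2M_0)^n+C\sum_{j<n}|a_j|(2M_j)^{n-j}.
$$
Since $M_j$ increases with $j$, the numbers $s_n=|a_n|/(2^nM_0\cdots M_{n-1})$ satisfy $s_n\le C(1+\sum_{j<n}s_j)$. Thus $s_n\le C(1+C)^n$. Also $M_0\cdots M_{n-1}=(m+n)!/m!\le2^{m+n}n!$. Therefore
$$|a_n|\le C^{m+n+1}n!.$$

*The remainder.* Let $Y_N=J-\sum_{j<N}a_jv^jB_j$. It vanishes to order at least $N$ at $0$. On $|v|=1/2$ we have $|J|\le C^{m+1}$ and $|B_j|\le C^{m+j+1}$. The Schwarz lemma therefore gives
$$|Y_N(v)|\le C^{m+N+1}N!\,|v|^N\qquad(|v|\le1/2).$$
By construction, $P_N(u)=\sum_{j<N}a_ju^{1-j}$ satisfies
$$J(1/u)P_N(f(u))-P_N(u)=J(1/u)-Y_N(1/u).$$
Evaluate this at $u_{n+1}$ and multiply by $V_{n+1}=V_n/J(1/u_{n+1})$:
$$
V_nP_N(u_n)-V_{n+1}P_N(u_{n+1})=V_n-V_{n+1}Y_N(1/u_{n+1}).
$$
By Lemma 1, $V_nP_N(u_n)\to0$, $\sum|V_n|\le C^{m+1}|u|$ and $|u_n|\ge c|u|$. Summing over $n$ yields
$$
\Bigl|\sum_{n\ge0}V_n-P_N(u)\Bigr|=\Bigl|\sum_{n\ge1}V_nY_N(1/u_n)\Bigr|\le C^{m+N+1}N!\,|u|^{1-N}.
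$$
Put $c_j=\sum_m\psi_{\alpha,m}a_{m,j}x^m$. For $\delta_1$ small, summing the estimates over $m$ proves the lemma. ∎

## 4. The upper bounds

We prove Theorem A(a), and A(b) on $(0,\beta)$. By compactness it suffices to work near a given $\alpha_0\in(0,\beta)$.

Fix $\varepsilon>0$ and $\theta\in(\pi/2,\pi)$. Choose $r>0$ such that, for all real $\alpha$ near $\alpha_0$,
$$\{|\alpha'-\alpha|\le r\}\subset D,\qquad\alpha+r<\beta,\qquad(1+\varepsilon)(\alpha-r)\ge\alpha .$$
Put
$$t=\log\frac1{2x},\qquad U=e^{\alpha t},\qquad H_k=\frac{|\partial_\alpha^kh_\alpha(x)|}{k!}.$$
For bounded $t$, joint analyticity gives $H_k\le C^{k+1}$. So assume that $t$ is large.

If $|\alpha'-\alpha|<\theta/t$, then $e^{\alpha't}\in\Sigma^+$ and $|e^{\alpha't}|\asymp U$. By (5) and Cauchy's estimate,
$$
H_k\le CU(t/\theta)^k.\tag{6}
$$
This proves A(a), and also (1) for $k=0$. For $k\ge1$ there are two cases.

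**Case 1: $U\le k^{1+\varepsilon}$.** Then $t\le(1+\varepsilon)\ell_k/\alpha$, and (6) gives
$$
H_k\le Ce^{\beta t}\Bigl(\frac{(1+\varepsilon)\ell_k}{\theta\alpha}\Bigr)^k.\tag{7}
$$

**Case 2: $U>k^{1+\varepsilon}$.** Split $\Phi^+(\alpha',x,e^{\alpha't})$ as in Lemma 3, with $N=k$.

For the remainder, apply Cauchy's estimate on $|\alpha'-\alpha|\le1/t$. Its contribution to $H_k$ is at most
$$C^{k+1}k!\,U^{1-k}t^k\le C^{k+1}U(kt/U)^k\le C^{k+1}U,$$
because $kt/U\le tU^{-\varepsilon/(1+\varepsilon)}$ is bounded.

The finite sum is holomorphic on the larger disc $|\alpha'-\alpha|\le r$. There $k\le e^{(\alpha-r)t}\le|e^{\alpha't}|\le e^{\beta t}$. So the sum is bounded by
$$e^{\beta t}\sum_{j<k}C^{j+1}j!\,k^{-j}\le C^{k+1}e^{\beta t}.$$
Applying Cauchy's estimate on this disc and adding the two contributions gives $H_k\le C^{k+1}e^{\beta t}$.

Since $\ell_k\to\infty$, the bound (7) holds in all cases. As $\varepsilon>0$ and $\theta<\pi$ are arbitrary, (1) follows for the pointwise derivatives. These bounds are locally uniform in $\alpha$, so Taylor's formula shows that the pointwise derivatives are derivatives in $\mathcal B_\beta$. ∎

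## 5. The Stokes phenomenon

Let $\Sigma^\uparrow=\Sigma^+\cap\Sigma^-\cap\{\operatorname{Im}u>0\}$ and $\xi(u)=\frac12\exp(-\operatorname{Log}u/\alpha)$. For $R_0$ large, define on $D\times\Sigma^\uparrow$
$$
S(\alpha,u)=(\Phi^+-\Phi^-)(\alpha,\xi(u),u)=\sum_{n\in\mathbb Z}\psi_\alpha(\xi(u)w_n)\,d_n .
$$

**Proposition 4.** For every $\alpha_0>0$, the function $S$ is not identically zero on $D\times\Sigma^\uparrow$.

*Proof.* The domains $D\times\Sigma^\uparrow$ are connected. Those belonging to nearby values of $\alpha_0$ overlap, and $S$ is given by the same series on each. So the property $S\equiv0$ is locally constant in $\alpha_0\in(0,\infty)$. It suffices to rule it out at $\alpha_0=1$.

Suppose $S(1,\cdot)\equiv0$, and drop the index $\alpha=1$. Then
$$E(x)=x+2x^2,\qquad b(y)=\tfrac14\bigl(\sqrt{1+8y}-1\bigr).$$
The functions $\Phi^\pm(1,x,1/(2x))$ are defined on two sectors that cover a punctured disc about $0$. They agree on one component of the overlap by assumption, and on the other by complex conjugation. Thus $h$ extends holomorphically to a punctured disc about $0$. We derive a contradiction in four steps.

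*Step 1: $h$ extends to $P=\{\operatorname{Re}y>0\}$.* It is holomorphic on $P\cap W_s$ for some $s>0$. The maps $b$ and $y\mapsto(1+y)/2$ both send $P$ into $P$ and $[0,1]$ into $[0,1]$. Their derivatives have modulus less than $1$ on $\overline P\setminus\{0\}$. So they send the compact set $\overline P\cap\overline{W_s}$ into $W_s$.

Hence (2) extends $h$ to $P\cap W_{s'}$ for some $s'>s$. The supremum of the admissible $s$ is therefore infinite. In particular, $\psi(y)=\frac12h(\frac{1+y}2)$ is holomorphic for $\operatorname{Re}y>-1$.

*Step 2: $h$ extends to $\Omega_3$, where $\Omega_j=\{\operatorname{Re}y>-j\}\setminus(-j,0]$.* The map $b$ sends $\mathbb C\setminus(-\infty,0]$ into $\Omega_{1/4}$. Its iterates tend to $0$ on the positive axis. By the theorems of Montel and Vitali, they tend to $0$ locally uniformly on the slit plane. Iterating (2) gives
$$h=\sum_{n<N}(\psi\circ b^n)(b^n)'+(h\circ b^N)(b^N)'.$$
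Taking $N$ large on each compact set, this extends $h$ to $\Omega_1$. Then $\psi$ is holomorphic on $\Omega_3$, and (2) extends $h$ to $\Omega_3$.

*Step 3: a symmetry.* For nonreal $x$ near $[-\frac14,0)$ with $\operatorname{Re}x>-\frac14$, the point $E(x)$ is nonreal and $b(E(x))=x$. So (2) gives
$$
h(x)=E'(x)\,(h-\psi)(E(x)).\tag{8}
$$
We know that $h$ continues holomorphically across $(-s,0)$ for small $s$. Since $x<E(x)<0$ on $[-\frac14,0)$, equation (8) propagates this continuation across $(-\frac14,0)$.

As $E(-\frac14)=-\frac18$, the right side of (8) is then holomorphic on a disc about $-\frac14$. By the identity theorem it equals $h$ on both the upper and lower half-discs. It is odd under $x\mapsto-\frac12-x$. By analytic continuation,
$$
h(x)=-h(-\tfrac12-x)\qquad(\operatorname{Im}x>0,\ -3<\operatorname{Re}x<\tfrac52).\tag{9}
$$

*Step 4: the contradiction.* Let $y\to-1$ with $\operatorname{Im}y>0$. By (9), $h(y)$ stays bounded. So does $b'(y)h(b(y))$, because $b(y)\to(-1+i\sqrt7)/4\in\Omega_3$. By (2), $h(\frac{1+y}2)$ stays bounded.

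Thus $h$ is bounded near $0$ in the upper half-plane, and by conjugation in the lower half-plane. Its singularity at $0$ is removable. Since $b(0)=0$ and $b'(0)=1$, equation (2) at $0$ gives $\psi(0)=0$. This contradicts $\psi>0$. ∎

To find the size of $S$ we use a Fatou coordinate. Write $g(u)=u+\alpha+\gamma/u+O(u^{-2})$ and put $A_0(u)=u/\alpha-\gamma\alpha^{-2}\operatorname{Log}u$. Then $\Theta=A_0\circ g-A_0-1$ is $O(u^{-2})$. By Lemma 1, the function
$$A(u)=A_0(u)+\sum_{n\ge0}\Theta(u_n)$$
is holomorphic on $D\times\Sigma^+$, and $A\circ g=A+1$. On slightly smaller sectors,
$$
A(u)=u/\alpha+O(\log|u|),\qquad A'(u)=1/\alpha+O(1/|u|).\tag{10}
$$

**Lemma 5.** There are functions $p_n(\alpha)$, $n\ge1$, holomorphic on a common neighbourhood of $\alpha_0$ and not all identically zero, such that $|p_n|\le C^n$ and
$$
S(\alpha,u)=\frac{A'(u)}{\xi'(u)}\sum_{n\ge1}p_n(\alpha)\,e^{2\pi inA(u)}.\tag{11}
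$$
For each $\eta>0$, this holds when $\eta<\arg u<\pi-\eta$, provided $|u|$ is large enough and $\alpha$ is close enough to $\alpha_0$.

*Proof.* We have $\xi(g(u))=\xi(u)w_1$. Shifting the index in the series for $S$ gives $S(\alpha,g(u))\,d_1=S(\alpha,u)$. Differentiating $\xi(f(u))=\xi(u)(1+1/u)$ gives $(\xi\circ g)'=d_1\xi'$. Also $(A\circ g)'=A'$. Hence $S\xi'/A'$ is invariant under $g$. By (5), it is $O(|u|^{-\kappa})$.

Let $\zeta$ be large and in a narrow sector about the positive imaginary axis. By (10) and Rouché's theorem, $A(u)=\zeta$ has a unique solution with $|u-\alpha\zeta|<c|\zeta|$. This solution $A^{-1}(\zeta)=\alpha\zeta+O(\log|\zeta|)$ is holomorphic in $(\alpha,\zeta)$. Uniqueness gives $A^{-1}(\zeta+1)=g(A^{-1}(\zeta))$.

Thus $(S\xi'/A')\circ A^{-1}$ extends to a $1$-periodic holomorphic function on an upper half-plane. It tends to $0$ at $i\infty$, uniformly in $\alpha$. Its Fourier series gives (11) near the imaginary axis, with $p_n$ holomorphic and $|p_n|\le C^n$.

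In the wider sector, $\operatorname{Im}A(u)\ge c|u|$ when $|u|$ is large and $\alpha$ is close to $\alpha_0$. So the series converges there, and (11) persists by the identity theorem. By Proposition 4, some $p_n$ is not identically zero. ∎

## 6. The lower bound

**Proposition 6.** Let $\alpha_0>0$, $0<\lambda<1/(\pi\alpha_0)$ and $s\in\mathbb N$. There is no constant $C$ such that
$$
\Bigl|\int\varphi\,\partial_\alpha^kh_\alpha\big|_{\alpha=\alpha_0}\,dx\Bigr|\le C\|\varphi\|_{C^s}\,k!\,(\lambda\ell_k)^k\tag{12}
$$
for all $k\ge0$ and all $\varphi\in C_c^\infty(0,1)$.

*Proof.* Suppose (12) holds. Choose $r_*$ with $\pi<r_*<\min\{2\pi,1/(\lambda\alpha_0)\}$.

*Rescaling.* Let $t\to\infty$ and $U=e^{\alpha_0t}$. Choose a smooth $\varphi_t\ge0$ of integral $1$, supported where $t\le\log\frac1{2x}\le t+U^{-2}$, with $\|\varphi_t\|_{C^s}\le e^{Ct}$. For bounded $z\in\mathbb C$ and $x\in\operatorname{supp}\varphi_t$, put
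$$
\alpha=\alpha_0+\frac zt,\qquad u=\exp\Bigl(\alpha\log\frac1{2x}\Bigr)=Ue^z+O(1/U).
$$
Define
$$F_t^\pm(z)=\int\varphi_t(x)\,\Phi^\pm(\alpha,x,u)\,dx .$$
Recall that $\theta<\pi$ is arbitrary in (5). So on any compact subset of $\{|\operatorname{Im}z|<\pi\}$, the function $F_t^+$ is holomorphic and $O(U)$ for large $t$. The same holds for $F_t^-$ on compact subsets of $\{0<\operatorname{Im}z<2\pi\}$.

*The size of $F_t^+-F_t^-$.* Let $z$ range over a compact subset of $\{|z|<\pi,\ \operatorname{Im}z>0\}$. Then $\xi(u)=x$, so
$$F_t^+-F_t^-=\int\varphi_t(x)\,S(\alpha,u)\,dx.$$
Let $n_0$ be the least index with $p_{n_0}\not\equiv0$. This function vanishes to at most finite order at $\alpha_0$, so $\log|p_{n_0}(\alpha)|=O(\log t)$. On the other hand, $|e^{2\pi iA(u)}|\le e^{-cU}$. Thus $S$ equals the $n_0$-th term of (11) times $1+o(1)$.

Since $u=Ue^z+O(1/U)$, that term is constant on $\operatorname{supp}\varphi_t$ up to a factor $1+o(1)$. Moreover, $\log|A'/\xi'|=O(t)$ and $A(u)=Ue^z/\alpha_0+o(U)$. Therefore, uniformly on the compact set,
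$$
\frac1U\log|F_t^+(z)-F_t^-(z)|\longrightarrow-\frac{2\pi n_0}{\alpha_0}\operatorname{Im}e^z.\tag{13}
$$

*A polynomial approximation to $F_t^+$.* Let $Q_t$ be the Taylor polynomial of $F_t^+$ at $0$ of degree $K=\lceil tU\rceil$. By (5) and (12), its $k$-th coefficient has modulus at most $e^{Ct}(\lambda\ell_k/t)^k$. Since $\ell_K/t\to\alpha_0$ and $\lambda\alpha_0r_*<1$, we get
$$|Q_t(z)|\le e^{Ct}\qquad(|z|\le r_*).$$
Also, $F_t^+=O(U)$ on each disc about $0$ of radius less than $\pi$. So Cauchy's estimates give
$$|F_t^+-Q_t|\le e^{-ctU}$$
on each compact subset of $\{|z|<\pi\}$, for large $t$.

*The maximum principle.* Let $\Omega=\{|z|<r_*,\ \operatorname{Im}z>\frac12\}$ and $G_t=Q_t-F_t^-$. Then $G_t$ is holomorphic near $\overline\Omega$, and $|G_t|\le e^{Ct}$ there. The error $e^{-ctU}$ is negligible in (13), so
$$
\frac1U\log|G_t(z)|\longrightarrow-\frac{2\pi n_0}{\alpha_0}\operatorname{Im}e^z\tag{14}
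$$
uniformly on compact subsets of $\Omega\cap\{|z|<\pi\}$. In particular, $|G_t|\le e^{-c_*U}$ on the disc $\Delta=\{|z-i\pi/2|\le\frac12\}$, for some fixed $c_*>0$.

Let $\omega$ be the harmonic function on $\Omega\setminus\Delta$ with boundary values $1$ on $\partial\Delta$ and $0$ on $\partial\Omega$. Since $\log|G_t|$ is subharmonic,
$$\log|G_t|\le Ct-c_*U\omega\quad\text{on }\Omega\setminus\Delta .$$
Evaluate this at $z=iy$, with $y<\pi$ close to $\pi$. Dividing by $U$ and using (14) gives
$$\frac{2\pi n_0}{\alpha_0}\sin y\ge c_*\,\omega(iy).$$
Letting $y\uparrow\pi$, we obtain $\omega(i\pi)\le0$. But $r_*>\pi$, so $i\pi$ is an interior point of $\Omega\setminus\Delta$, where $\omega>0$. This is a contradiction. ∎

**Proof of Theorem A(c).** The upper bound is (1). For an integer $s\ge\beta$ and $\varphi\in C_c^\infty(0,1)$ we have $|\varphi(x)|\le\|\varphi\|_{C^s}x^s$. Hence $|\int\varphi F|\le\|\varphi\|_{C^s}\|F\|_\beta$. If the limsup at $\alpha_0$ were less than $1/(\pi\alpha_0)$, then (12) would hold for some $\lambda<1/(\pi\alpha_0)$, contrary to Proposition 6. ∎

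## 7. Smoothness at $\alpha=0$

Fix $k\ge1$ and $\beta>0$. Choose $a>0$ with $(2k+2)a<\min\{1,\beta\}$. We show that $h_\alpha(x)$ is $C^k$ in $\alpha\in[0,a]$, with
$$
\sup_{\alpha\in[0,a]}\|\partial_\alpha^ih_\alpha\|_\beta<\infty\qquad(i\le k).\tag{15}
$$
By Taylor's formula, $\alpha\mapsto h_\alpha\in\mathcal B_\beta$ is then $C^{k-1}$ on $[0,a]$, and hence on $[0,\beta)$ by Section 4. As $k$ is arbitrary, this completes the proof of Theorem A(b).

*Real orbits.* Let $\alpha\in[0,a]$, $x\in(0,1]$ and $x_n=b_\alpha^n(x)$. Since $E_\alpha\ge E_a$ on $[0,\frac12]$, we have $x_n\le b_a^n(x)$. Also $u-u(1+1/u)^{-a}\ge c$ for $u\ge1$. Hence
$$
x_n\le x\bigl(1+cn(2x)^a\bigr)^{-1/a}.\tag{16}
$$

*Complex perturbations.* Fix $n$ and put
$$t_j=\log\frac1{2x_j},\qquad M=t_0+n+3,\qquad \sigma=\frac1{10M^2}.$$
In this coordinate $E_\alpha$ becomes $\Gamma_\alpha(s)=s-\operatorname{Log}(1+e^{-\alpha s})$. We have $\Gamma_\alpha(t_j)=t_{j-1}$ and $0\le t_j\le t_0+j$ for $j\ge1$.

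Let $1\le j\le n$, $|\alpha'-\alpha|<\sigma$ and $|s-t_j|<1$. Then $|s|\le M$ and $|\operatorname{Im}(\alpha's)|<1$. So $p=1/(1+e^{\alpha's})$ satisfies $|p|\le1$ and $\operatorname{Re}p>0$. Consequently,
$$\operatorname{Re}\partial_s\Gamma_{\alpha'}=\operatorname{Re}(1+\alpha'p)\ge1-\sigma,\qquad|\partial_{\alpha'}\Gamma_{\alpha'}|=|sp|\le M.$$
Thus $\Gamma_{\alpha'}$ multiplies distances in the disc $|s-t_j|<1$ by at least $1-\sigma$, and $|\Gamma_{\alpha'}(t_j)-t_{j-1}|\le M\sigma$.

It follows that a point within distance $d$ of $t_{j-1}$ has a unique preimage in this disc, within distance $(d+M\sigma)/(1-\sigma)$ of $t_j$, provided this number is less than $1$. Starting within $\frac14$ of $t_0$, all the successive distances are at most
$$(1-\sigma)^{-n}\bigl(\tfrac14+nM\sigma\bigr)<1.$$
So $b^n_{\alpha'}(x')$ is holomorphic, and of modulus at most $3x_n$, for $|\alpha'-\alpha|<\sigma$ and $|x'-x|<x/5$. Cauchy's estimates give
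$$
|\partial_\alpha^i\partial_x^jb_\alpha^n(x')|\le C_{i,j}M^{2i}x^{-j}x_n\qquad(|x'-x|\le x/10).\tag{17}
$$

*The induced density.* Take $x\in[\frac12,1]$ in (17). The $\chi_n''$ are then uniformly bounded on a fixed complex neighbourhood of $[0,1]$. So there is $\delta>0$ with $\chi_n(W_\delta)\subset W_{3\delta/4}$ for all $n$ and all $\alpha\in[0,a]$.

By (16), (17) and the chain rule, the $i$-th $\alpha$-derivative of the $n$-th summand of $\mathcal L_\alpha$ has norm $O((n+1)^{2i-1/a})$ on $H^\infty(W_\delta)$. This is summable for $i\le k$. Hence $\mathcal L_\alpha$ is $C^k$ in operator norm. The Riesz projection argument of Lemma 2 shows that $\psi_\alpha\in H^\infty(W_\delta)$ is $C^k$ on $[0,a]$.

*The full density.* By (16) and (17), the series (3) can be differentiated termwise $i\le k$ times, and
$$
|\partial_\alpha^ih_\alpha(x)|\le C\sum_{n\ge0}\frac{(t_0+n+3)^{2k}}{(1+cn(2x)^a)^{1/a}}\le C(t_0+3)^{2k}x^{-(2k+1)a}\le Cx^{-\beta}.
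$$
This proves (15). ∎

## 8. Observables

**Proof of Theorem B(d).** Fix $\alpha_0\in(0,1]$. Choose $x_*>0$ so small that $2x_*<\delta_1$, that $\varphi$ extends holomorphically to $|x|<2x_*$, and that $(2x_*)^{-\alpha_0}>2R_0$. Shrink $D$ so that $u_*=(2x_*)^{-\alpha}\in\Sigma^+$ for $\alpha\in D$.

By Lemma 2, $\int_{x_*}^1\varphi h_\alpha$ is holomorphic near $\alpha_0$. By Lemma 3, $\Psi=\Phi^+-c_0u$ is bounded. Write $\varphi(x)c_0(\alpha,x)=\sum_m\mu_m(\alpha)x^m$. For real $\alpha<1$ in $D$, equation (5) and the substitution $x=x_*e^{-s/\alpha}$ give
$$
\begin{aligned}
\int_0^{x_*}\varphi h_\alpha={}&2^{-\alpha}\sum_{m\ge0}\frac{\mu_m(\alpha)\,x_*^{m+1-\alpha}}{m+1-\alpha}\\
&+\frac{x_*}\alpha\int_0^\infty\varphi(x_*e^{-s/\alpha})\,\Psi(\alpha,x_*e^{-s/\alpha},u_*e^s)\,e^{-s/\alpha}\,ds .
\end{aligned}
$$
For complex $\alpha\in D$, we have $u_*e^s\in\Sigma^+$ and $|e^{-s/\alpha}|\le e^{-\kappa s}$. So the last integral is holomorphic in $\alpha$. The series is holomorphic near $\alpha_0$, except for at most a simple pole at $\alpha=1$, with residue $-\frac12\varphi(0)\psi_1(0)$.

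Taking $\varphi=1$, we see that $Z$ is analytic on $(0,1)$ and has a simple pole at $1$ with nonzero residue. Also $Z\ge1$ on $(0,1)$. Thus $1/Z$ and $R_\varphi=Z^{-1}\int\varphi h_\alpha$ are holomorphic near $(0,1]$. Their values at $1$ are $0$ and $\varphi(0)$ respectively. ∎

**Normalisation.** Multiplication by a scalar analytic function of $\alpha$ preserves bounds of the form $Ck!(\lambda\ell_k)^k$, with the same $\lambda>0$. This follows from Leibniz's rule and
$$
\sum_{j\le k}C^{j+1}(\lambda\ell_{k-j})^{k-j}\le C(\lambda\ell_k)^k\sum_{j\le k}\Bigl(\frac C{\lambda\ell_k}\Bigr)^j\le C'(\lambda\ell_k)^k.\tag{18}
$$
Both $Z$ and $1/Z$ are analytic on $(0,1)$, and they are smooth on $[0,1)$ by Theorem A(b). Hence Theorem A(b), A(c) and Proposition 6 also hold for $\rho_\alpha$. So does A(a), by Leibniz's rule and $1-\log x\ge1$. This completes the proof of Theorem A.

**Proof of Theorem B(a).** By Hölder's inequality, integration against $\varphi\in L^q$ is a bounded functional on $\mathcal B_\beta$ for every $\beta<1-1/q$. Apply Theorem A(b) to $\rho_\alpha$. ∎

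**Proof of Theorem B(b).** Fix a rational $\alpha\in(0,1)$ and a rational $\lambda\in(0,1/(\pi\alpha))$. The linear functionals
$$\varphi\longmapsto\frac{R_\varphi^{(k)}(\alpha)}{k!\,(\lambda\ell_k)^k},\qquad k\ge0,$$
are continuous on the Fréchet space $C^\infty[0,1]$. By Proposition 6 for $\rho_\alpha$, they are not equicontinuous. By the Banach–Steinhaus theorem, the set of $\varphi$ at which they are bounded is meagre.

Outside the countable union of these meagre sets, the limsup in B(b) is at least $1/(\pi\alpha)$ at every rational $\alpha$. Part (a) gives equality. If $R_\varphi$ were analytic on some interval, the limsup would vanish there. ∎

**Proof of Theorem B(c).** Write
$$R_\varphi(\alpha)=\varphi(0)+\frac1{Z(\alpha)}\int(\varphi-\varphi(0))\,h_\alpha\,dx .$$
Integration against $\varphi-\varphi(0)$ is bounded on $\mathcal B_\beta$ for $1<\beta<1+\eta$. The function $1/Z$ is smooth on $[0,1]$, analytic on $(0,1]$, and zero at $1$. The claim follows from Theorem A(b) and (18). ∎
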